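\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\jh}{\hat\jmath}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Critical percolation on groups of polynomial growth\\ sees more than the dimension}
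\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate whether the critical behaviour of percolation on a group of polynomial growth is determined by the growth dimension. In the upper critical dimension six there are exactly three geometries: $\Z^6$, the Heisenberg group $H_5$, and $H_3\times\Z^2$. On each of them we consider the same spread-out model, whose edge weights have infinite range but finite variance.

We prove that the critical cluster has at least $n$ vertices with probability $n^{-1/2}(\log n)^{\hat\delta+o(1)}$, and that the three geometries have three different exponents. On $\Z^6$ one finds the predicted value $2/7$, whereas $\hat\delta=2\pi^2/(8\pi^2-9)$ on $H_5$ and $\hat\delta=6\pi^2/(23\pi^2-24\log 2)$ on $H_3\times\Z^2$. The geometry enters through the mean square displacement of a Brownian loop.
\end{abstract}

\section{Introduction}

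In Bernoulli percolation, edges are opened independently and one studies the resulting connected components, called \emph{clusters}. On transitive graphs, the qualitative picture is now well understood: the transition is sharp from both sides \cite{DT16,CMT24,DER26}, and there is no infinite cluster at a non-trivial critical point \cite{OAI26}.

A transitive graph of polynomial growth has a dimension $d$, meaning that its balls have volume of order $r^d$. In the supercritical regime, $d$ determines the decay exponent of large finite clusters, and Martineau and Panagiotis \cite{MP25} showed that the constants in such estimates can be read from a large ball. Near the critical point, their discussion relies on the paradigm of universality. The strongest form of this paradigm is due to Halberstam and Hutchcroft \cite{HH22}. On the basis of simulations, they conjectured that critical exponents depend only on $d$, even across non-Euclidean geometries. They added that they are inclined to believe the same of logarithmic corrections at the upper critical dimension.

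In this article, we show that logarithmic corrections do depend on the geometry. The upper critical dimension of percolation is six. By the theorems of Gromov and Trofimov and the Bass--Guivarc'h formula, a transitive graph of dimension six is quasi-isometric to exactly one of
\[
\Z^6,\qquad H_5,\qquad H_3\times\Z^2 .
\]
Here $H_{2n+1}$ is generated by $a_1,b_1,\dots,a_n,b_n$, where all the commutators $[a_l,b_l]$ equal the same central element $c$ and all other pairs of generators commute. It has dimension $2n+2$.

Let $\Gamma$ be one of these three groups, with identity $o$, standard symmetric generating set $S$ and word length $|\cdot|$. Let $\Delta f(x)=\sum_{s\in S}(f(x)-f(xs))$ and let $p_u=e^{-u\Delta}$ be the heat kernel. Given $\vartheta\ge2$ and $L\ge1$, set
\begin{equation}\label{eq:J}
J=\int_0^\infty e^{-t}\,p_{\sigma(t)}\,dt,\qquad \sigma(t)=\frac{Le^t}{(1+t)^{\vartheta}}.
\end{equation}
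Thus $J$ is the law of simple random walk at an independent time of finite mean, and $\sum_x|x|^2J(o,x)<\infty$. Under $\PP_\beta$, each pair $\{x,y\}$ is open with probability $1-e^{-\beta J(x,y)}$. We write $K$ for the cluster of $o$ and $\beta_c$ for the critical parameter.

\begin{theorem}\label{thm:main}
For every $\vartheta\ge2$ and every $L$ large enough, we have
\[
\PP_{\beta_c}(|K|\ge n)=n^{-1/2}(\log n)^{\hat\delta(\Gamma)+o(1)}\qquad\text{as }n\to\infty,
\]
where
\begin{gather*}
\hat\delta(\Z^6)=\frac27=0.2857\dots,\qquad
\hat\delta(H_5)=\frac{2\pi^2}{8\pi^2-9}=0.2821\dots,\\
\hat\delta(H_3\times\Z^2)=\frac{6\pi^2}{23\pi^2-24\log2}=0.2814\dots
\end{gather*}
\end{theorem}

The exponent is insensitive to $L$ and $\vartheta$, and its definition does not involve distances. Yet it tells the three geometries apart. The two-point function displays the same phenomenon.

\begin{theorem}\label{thm:two}
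For every $\vartheta\ge2$ and every $L$ large enough, we have
\[
\sum_{|x|\le r}\PP_{\beta_c}(o\longleftrightarrow x)=r^2(\log r)^{\hat\eta+o(1)}\qquad\text{as }r\to\infty,
\]
with $\hat\eta=1/21$ on $\Z^6$ and $\hat\eta=3/(8\pi^2-9)$ on $H_5$.
\end{theorem}

The Euclidean values serve as our benchmark. They are those predicted for short-range percolation by the renormalisation group \cite{EGG78}; see \cite{Hut25,BH26} for recent accounts. The closest rigorous work is that of Hutchcroft \cite{Hut25}. For weights $|x|^{-d-\alpha}$ on $\Z^d$ with $d=3\alpha<6$, he obtained $\hat\delta=1/4$, with no correction to the two-point function. Spread-out models on $\Z^6$ with $\alpha=2$ were treated by Chen and Sakai \cite{CS19}. In both works the variance is infinite, and this suppresses the effect studied here.

\begin{remark}
The weights \eqref{eq:J} have infinite range, and our proof uses their tail. We therefore do not obtain an example of bounded degree. Nor do we disprove the conjecture of \cite{HH22} on power-law exponents; see Section~\ref{sec:questions}.
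\end{remark}

To prove the theorems, we switch on the terms of \eqref{eq:J} one after the other and follow the moments of the cluster through differential equations. This idea comes from \cite{Hut25}. Two quantities evolve slowly: a branching constant $V$ and a diffusion constant $D$. To first order, the flow of $V$ is the same in all three geometries. The flow of $D$ is proportional to the mean square horizontal displacement of a Brownian loop. In a Heisenberg group a loop must enclose zero signed area, which makes it smaller.

Because the variance is finite, the edges being added are much shorter than the clusters they join, and the interaction between two clusters must be computed at short distances. Our main tool is a two-sided comparison of this interaction with a sum over trees. Operator estimates take the place of the Fourier transform.

\paragraph{Structure of the paper}
Section~\ref{sec:walk} contains the facts we need on random walks. Section~\ref{sec:trees} proves exact inequalities for percolation. In Section~\ref{sec:flow} we compute the flow of $V$ and $D$, and in Section~\ref{sec:proof} we deduce the theorems. Section~\ref{sec:questions} lists two questions.

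\section{Random walks in dimension six}\label{sec:walk}

There is no percolation in this section. Its main result, Lemma~\ref{lem:traces}, is the source of the three exponents.

\subsection{Definitions}

Write $\Gamma=\prod_i\Gamma_i$, with one or two factors, each of the form $\Z^n$ or $H_{2n+1}$. The factor $\Gamma_i$ has dimension $d_i$, generating set $S_i$, word length $|\cdot|_i$ and Laplacian $\Delta_i$. Let $h_i:\Gamma\to\Z$ be the homomorphism sending the first generator of $\Gamma_i$ to $1$ and the other generators to $0$.

A \emph{kernel} is a summable function $f$ on $\Gamma$, identified with the matrix $f(x,y)=f(x^{-1}y)$. Products of kernels are matrix products. We write $\|f\|_p$ for the $\ell^p$ norm, $\|f\|_\op$ for the operator norm on $\ell^2(\Gamma)$, and $\Tr f=f(o)$. Once an index $i$ is fixed, we put $f_q(x)=e^{\mathrm iqh_i(x)}f(x)$ and $\hat f(q)=\sum_xf_q(x)$. The map $f\mapsto f_q$ is a trace-preserving unitary conjugation, and $|\hat f(q)|\le\|f\|_\op$ by amenability.

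Given numbers $D_i>0$, we set
\[
\LL=\sum_iD_i\Delta_i,\qquad D^3=\prod_iD_i^{d_i/2}.
\]
We use the non-commutative H\"older inequality and the following consequence of the inequalities for singular numbers in \cite{FK86}. Let $\varphi_l\ge0$ be non-increasing functions. Suppose that each $f_l$ either is self-adjoint with $|f_l|\le\varphi_l(\LL)$, or is the image of such an operator under $f\mapsto f_q$, or satisfies $\|f_l\|_\op\le\varphi_l$ with $\varphi_l$ constant. Then
\begin{equation}\label{eq:FK}
|\Tr(f_1\cdots f_n)|\le\Tr\big(\varphi_1(\LL)\cdots\varphi_n(\LL)\big).
\end{equation}

\subsection{Brownian loops}

The heat kernel of $\Gamma_i$ is at most $Cu^{-d_i/2}$. Its $n$-th moment is at most $C_nu^{n/2}$ for $u\ge1$, and it gives variance $2u$ to $h_i$. After diffusive rescaling, it converges uniformly to the heat kernel $\mathfrak p_u$ of the sub-Laplacian of the corresponding Lie group. See \cite{Ale02}; the continuous-time statements follow from those for the lazy walk by Poissonisation. In particular,
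\begin{equation}\label{eq:heat}
\Tr e^{-u\LL}\le C(Du)^{-3},\qquad \Tr e^{-u\LL}\sim c_\Gamma(Du)^{-3}\quad\text{as }\min_iD_iu\to\infty,
\end{equation}
for a constant $c_\Gamma>0$. Define
\[
\kappa_i=\frac1{\mathfrak p_1(o)}\int_0^1\!\!\int h_i^2\,\mathfrak p_\theta\,\mathfrak p_{1-\theta}\;dx\,d\theta,
\qquad \kappa=\frac12\sum_id_i\kappa_i .
\]

\begin{lemma}\label{lem:traces}
The constant $\kappa_i$ equals $1/3$ for $\Z^n$, $4\log2/\pi^2$ for $H_3$, and $3/\pi^2$ for $H_5$. Let $G=(m+\LL)^{-1}$. If $D_i/m\to\infty$ and $\sigma m/D_i\to0$ for all $i$, then
\[
m\Tr(p_\sigma G^4)\sim\frac{c_\Gamma}{6D^3},\qquad
m\sum_zh_i(z)^2\,(p_\sigma G^2)(z)\,G(z)\sim\frac{c_\Gamma\kappa_iD_i}{2D^3}.
\]
\end{lemma}

\begin{proof}
For $\Z^n$, we have $\kappa_i=\int_0^12\theta(1-\theta)\,d\theta=1/3$. For $H_{2n+1}$, the Fourier transform of $\mathfrak p_u$ in the central variable is \cite{Gav77}
\[
\Big(\frac{y}{4\pi\sinh uy}\Big)^n\exp\Big(-\frac{y\coth uy}{4}\,|x|^2\Big),\qquad x\in\mathbb R^{2n}.
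\]
The product of these functions for $u=\theta$ and $u=1-\theta$ is a Gaussian. Its mass is $(y/4\pi\sinh y)^n$, and its variance in each coordinate is $2\sinh(\theta y)\sinh((1-\theta)y)/(y\sinh y)$. The average of this variance over $\theta$ is $(y\coth y-1)/y^2$. By Plancherel's formula,
\[
\kappa_i=\int_0^\infty\Big(\frac y{\sinh y}\Big)^n\frac{y\coth y-1}{y^2}\,dy\;\Big/\int_0^\infty\Big(\frac y{\sinh y}\Big)^ndy .
\]
The two integrals are $\log2$ and $\pi^2/4$ for $n=1$, and $1/2$ and $\pi^2/6$ for $n=2$.

Now use $G^n=\int_0^\infty\frac{u^{n-1}}{(n-1)!}e^{-mu}e^{-u\LL}du$. The first asymptotic follows from \eqref{eq:heat} by dominated convergence. The second sum equals $\iint ue^{-m(u+v)}B(u,v)\,du\,dv$, where
\[
B(u,v)=\sum_zh_i(z)^2\,(p_\sigma e^{-u\LL})(z)\,e^{-v\LL}(z)\le CD_iD^{-3}(u+v)^{-2}.
\]
For $u,v$ of order $1/m$, the local limit theorem gives $B(u,v)\sim c_\Gamma D_iD^{-3}(u+v)^{-2}b(\frac u{u+v})$, where $b(\theta)=b(1-\theta)$ and $\int_0^1b=\kappa_i$. Since $\int_0^1\theta b(\theta)\,d\theta=\kappa_i/2$, dominated convergence concludes the proof.
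\end{proof}

\subsection{A Taylor formula}

\begin{lemma}\label{lem:taylor}
Let $R_i\ge1$, and put $\Lambda=\sum_iR_i^2\Delta_i$ and $\langle x\rangle=1+\sum_i|x|_i/R_i$. Let $\delta$ be a real symmetric kernel with $\sum_x\delta(x)=0$. Then
\[
\|\delta f\|_2\le C\Big(\sum_x\langle x\rangle^n|\delta(x)|\Big)\|\Lambda^{n/2}f\|_2
\]
holds for $n=2$. It holds for $n=3$ if moreover, for each $i$, the kernel $\delta$ is invariant under the automorphisms of $\Gamma_i$ that preserve $S_i$ and $\sum_xh_i(x)^2\delta(x)=0$.
\end{lemma}

\begin{proof}
Let $\mathsf u_x$ be right translation by $x$, and let $\nabla_s=\mathsf u_s-1$. We first work in a single factor and prove the Riesz bound
\begin{equation}\label{eq:riesz}
N_n(f):=\max_{s_l\in S_i}\|\nabla_{s_1}\cdots\nabla_{s_n}f\|_2\le C_n\|\Delta_i^{n/2}f\|_2 .
\end{equation}
It is clear for $n\le1$ and for abelian factors. In a Heisenberg factor, we decompose over the spectrum of the central operator $\zeta=\mathsf u_c-1$ and treat $\zeta$ as a scalar. The commutator of $\nabla_{a_1}$ and $\nabla_{b_1}$ is $\mathsf u_{a_1b_1}$ times a scalar of modulus $|\zeta|$. Hence $|\zeta|\,|\langle\mathsf u_{a_1b_1}f,f\rangle|\le2\langle\Delta_if,f\rangle$. Since $\operatorname{Re}\langle\mathsf u_{a_1b_1}f,f\rangle\ge\|f\|_2^2-2\langle\Delta_if,f\rangle$, we get $|\zeta|\le6\Delta_i$.

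If $\mathsf w$ is a word of length $n$ in the $\nabla_s$, then $[\Delta_i,\mathsf w]$ is a combination of boundedly many words of length at least $n$, with coefficients $O(|\zeta|)$. Therefore
\[
N_{n+1}(f)^2\le\max_{\mathsf w}\langle\Delta_i\mathsf wf,\mathsf wf\rangle\le N_{n-1}(\Delta_if)N_{n+1}(f)+C|\zeta|N_n(f)^2,
\]
and \eqref{eq:riesz} follows by induction. Operators from different factors commute, so that in $\Gamma$ each $\nabla_s$ with $s\in S_i$ costs a factor $R_i^{-1}\Lambda^{1/2}$.

Write $x=s_1^{n_1}\cdots s_r^{n_r}c^{n_0}$ in normal form. Give weight $1$ to $\nabla_s$ and to $n_1,\dots,n_r$, and weight $2$ to $\zeta$ and $n_0$. Expand the factors of $\mathsf u_x$ by the binomial formula, from right to left, keeping the terms of weight less than $n$. Their coefficients are polynomials of weight less than $n$. By \eqref{eq:riesz} and the bound $|\mathsf u_c^{n_0}-1-n_0\zeta|\le C|n_0\zeta|^{3/2}$, the remainder applied to $f$ has norm at most $C\langle x\rangle^n\|\Lambda^{n/2}f\|_2$.

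It remains to see that $\delta$ annihilates these polynomials. The functions $n_1,\dots,n_r$ are odd under inversion. So is the central exponential coordinate, which differs from $n_0$ by a quadratic form in $n_1,\dots,n_r$. Under the additional hypotheses, $\delta$ annihilates every such quadratic form.
\end{proof}

\section{Interactions are bounded by trees}\label{sec:trees}

Fix $\beta\in[1/2,2]$ and put
\[
w_t=\beta e^{-t},\qquad \jh_t=p_{\sigma(t)},\qquad j_t=w_t\jh_t.
\]
Let each pair $\{x,y\}$ become open at rate $j_t(x,y)$, so that the configuration at time $\infty$ has law $\PP_\beta$. We only consider times at which $\chi_t=\EE_t|K|$ is finite. The weights then have exponential tails and the model is subcritical, so the sums below converge and can be differentiated term by term. Primes denote time derivatives, and an expression containing $j(u,v)$ is summed over $u$ and $v$.

\subsection{Two and three clusters}

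Let $A,B,C$ be finite families of vertices, and write $Au$ for $A$ with the vertex $u$ appended. Let $\tau(A)$ be the probability that $A$ lies in a single cluster, which we call $K_A$. Let $\tau(A|B)$ and $\tau(A|B|C)$ be the probabilities that each family lies in a single cluster and that these clusters are distinct. A superscript $O$ means that the finite set $O$ has been deleted from $\Gamma$. The \emph{interaction} of $A$ and $B$ is
\[
W^O(A;B)=\tau^O(A)\tau^O(B)-\tau^O(A|B)=\EE^O\big[\one_A\,(\tau^O(B)-\tau^{O\cup K_A}(B))\big]\ge0,
\]
where $\one_A$ indicates that $A$ is connected. If $|B|\le3$, the BK inequality gives, for every set $Z$,
\begin{equation}\label{eq:cut}
\tau^O(B)-\tau^{O\cup Z}(B)\le\sum_{z\in Z}\Xi(B,z),\qquad \Xi(B,z):=\sum_{b\in B}\tau(bz)\,\tau\big((B\setminus b)z\big).
\end{equation}
Russo's formula reads $\tau^O(A)'=\sum j(u,v)\tau^O(A_1u|vA_2)$, the sum being over the \emph{splits} $\{A_1,A_2\}$ of $A$ into two non-empty parts. The same reasoning applies to $\tau^O(A|B)$, with an additional negative term for the edges joining $K_A$ to $K_B$. Setting $R^O(P,Q;C)=\tau^O(P|Q)\tau^O(C)-\tau^O(P|Q|C)$, we obtain
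\begin{equation}\label{eq:W}
W^O(A;B)'=j(u,v)\Big[\tau^O(Au|vB)+\sum_{\{A_1,A_2\}}R^O(A_1u,vA_2;B)+\sum_{\{B_1,B_2\}}R^O(B_1u,vB_2;A)\Big].
\end{equation}

\begin{lemma}\label{lem:three}
Let $\overline W=\sup_OW^O$. Then $R^O(P,Q;C)\le\tau(Q)\overline W(P;C)+\tau(P)\overline W(Q;C)$. The quantity
\[
\Theta(P,Q,C)=\tau(Q)W(P;C)+\tau(P)W(Q;C)-R(P,Q;C)
\]
is symmetric in its three arguments. If $C=\{c_1,c_2\}$ and $|P|,|Q|\le3$, then $\Theta(P,Q,C)$ is at most
\[
\sum_z\Big[W(Pz;C)\Xi(Q,z)+W(Qz;C)\Xi(P,z)+\tau(Qz)\big(W(P;c_1z)\tau(zc_2)+\tau(c_1z)W(P;zc_2)\big)\Big].
\]
\end{lemma}

\begin{proof}
Conditioning on $K_P$ and then on $K_Q$ gives
\[
R^O(P,Q;C)=\EE^O\Big[\one_P\Big(\tau^{O\cup K_P}(Q)\big(\tau^O(C)-\tau^{O\cup K_P}(C)\big)+W^{O\cup K_P}(Q;C)\Big)\Big],
\]
whence the first claim. Symmetry follows by writing $\tau(P|Q)=\tau(P)\tau(Q)-W(P;Q)$.

Say that $Z$ \emph{cuts} $C$ if $C$ is connected, but not after deleting $Z$. Let $\gamma_C(Z)$ be the probability of this event, and let $\gamma_C(Z_1,Z_2)$ be the probability that each of $Z_1$ and $Z_2$ cuts $C$. We have
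\[
\tau(C)-\tau^{Z_1\cup Z_2}(C)\ge\gamma_C(Z_1)+\gamma_C(Z_2)-\gamma_C(Z_1,Z_2).
\]
Take $Z_1=K_P$ and $Z_2=K_Q$, and integrate over the event that $P$ and $Q$ lie in two distinct clusters. This yields
\[
\Theta\le\EE[\one_P\gamma_C(K_P)\gamma_Q(K_P)]+\EE[\one_Q\gamma_C(K_Q)\gamma_P(K_Q)]+\EE[\one_P\one_Q\one_{K_P\ne K_Q}\gamma_C(K_P,K_Q)].
\]
In the first two terms, we bound $\gamma_Q$ and $\gamma_P$ by \eqref{eq:cut}. For the third, suppose that both $Z_1$ and $Z_2$ cut $C$. A simple open path from $c_1$ to $c_2$ contains some $z\in Z_2$, and $Z_1$ cuts $\{c_1,z\}$ or $\{z,c_2\}$, say the former. That event is witnessed by the first part of the path together with the closed edges, disjointly from the second part of the path. By the van den Berg--Kesten--Reimer inequality \cite{Rei00},
\[
\gamma_C(Z_1,Z_2)\le\sum_{z\in Z_2}\big(\gamma_{c_1z}(Z_1)\tau(zc_2)+\tau(c_1z)\gamma_{zc_2}(Z_1)\big).
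\]
Finally, given $K_P$, the probability that $Qz$ lies in another cluster is at most $\tau(Qz)$.
\end{proof}

\subsection{Trees}

We now refine the tree-graph inequalities of \cite{AN84} by using the clusters of an earlier time $t_0$ as vertices. Regard the two-point function $\tau$ as a kernel, and define
\[
\partial_sT(r,s)=\tau_sj_sT(r,s),\quad T(r,r)=1,\qquad I_s=\int_{t_0}^sT(t_0,r)^*j_rT(t_0,r)\,dr .
\]
Since $\tau'\le\tau j\tau$, we have $\tau_s\le T(t_0,s)\tau_{t_0}$.

A \emph{tree on $A$} has its leaves labelled by $A$, and its other vertices have degree at least $3$. Its value at time $s$ is the following product, summed over all the variables $y$. A vertex of degree $n$ carries $\tau_{t_0}(y_1\dots y_n)$, with one variable for each incident edge. An edge ending at a leaf $x$ carries $T(t_0,s)(x,y)$, and an internal edge carries $I_s(y,\tilde y)$. Let $\bar\tau(A)$ be the sum of the values of all trees on $A$, with $\bar\tau(A)=\tau(A)$ if $|A|=2$.

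For $|B|\le3$, let $F(A;B)$ be the sum of the values of two kinds of trees on $A\cup B$.
\begin{itemize}
\item Trees with an internal edge separating $A$ from $B$.
\item Trees with a vertex each of whose branches leads only to $A$ or only to $B$, with at least two branches of each type. This vertex carries $\sum_z\tau_{t_0}(Yz)\Xi_{t_0}(\tilde Y,z)$ instead, where $Y$ and $\tilde Y$ are its variables of the two types.
\end{itemize}

\begin{lemma}\label{lem:trees}
At all times $s\ge t_0$, we have $\tau(A)\le\bar\tau(A)$ and, for $|B|\le 3$, $W(A;B)\le F(A;B)$.
\end{lemma}

\begin{proof}
Differentiating an edge cuts the tree in two. Hence $\bar\tau(A)'=\sum_{\{A_1,A_2\}}j(u,v)\bar\tau(A_1u)\bar\tau(vA_2)$ for $|A|\ge3$, and
\begin{equation}\label{eq:F}
F(A;B)'=j(u,v)\Big[\bar\tau(Au)\bar\tau(vB)+\sum_{(A_1,A_2)}F(A_1u;B)\bar\tau(vA_2)+\sum_{(B_1,B_2)}F(A;B_1u)\bar\tau(vB_2)\Big],
\end{equation}
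where the splits are now ordered. By \eqref{eq:W} and Lemma~\ref{lem:three}, the functions $\tau$ and $\overline W$ satisfy the corresponding integral inequalities. The claimed bounds hold for them at time $t_0$, by \eqref{eq:cut}. We conclude by Gr\"onwall's lemma and induction on the number of points.
\end{proof}

\section{The flow to first order}\label{sec:flow}

\subsection{Definitions and statement of Proposition~\ref{prop:flow}}

Let $M=\EE|K|^2$ and $N=\EE|K|^3$, and define
\[
\lambda=w\chi,\qquad V=\frac M{\chi^3},\qquad \xi_i^2=\frac1{2\chi}\sum_xh_i(x)^2\tau(x),\qquad D_i=\frac{\xi_i^2}\chi,\qquad \xi^2=D\chi,\qquad g=\frac{c_\Gamma V^2}{D^3}.
\]
The tree-graph inequalities give $V\le1$ and $N\le3\chi^5$. Set
\[
W_1(x,y)=\sum_{a,b}W(xa;yb),\qquad W_2(x,y)=\sum_{a,\tilde a,b}W(xa\tilde a;yb),\qquad E(a,b)=j(u,v)W(ua;vb),
\]
and define $F_1$, $F_2$ and $\bar E$ from $F$ in the same way. With $k=\Tr(\jh W_1)/\chi^2$ and $\tilde k=\Tr(\jh W_2)/(M\chi)$, Russo's formula gives $\tau'=\tau j\tau-E$ and
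\begin{equation}\label{eq:exact}
\begin{gathered}
\chi'=\lambda(1-k)\chi,\qquad M'=3\lambda(1-\tilde k)M,\qquad(\log V)'=3\lambda(k-\tilde k),\\
D_i'=\sigma w+2\lambda kD_i-\frac1{2\chi^2}\sum_xh_i(x)^2E(x).
\end{gathered}
\end{equation}
Note that $0\le E\le\tau j\tau$ and $\|E\|_1=\lambda k\chi$. From now on, $L$ is large, $t_*=L^{1/(3\vartheta)}$, and constants depend only on $\Gamma$ and $\vartheta$.

\begin{definition}
A time $s$ is \emph{regular} if, at that time and for all $i$,
\[
k,\ \tilde k,\ |(\log D_i)'|\le s^{-1/2},\qquad g\le s^{-1},\qquad V\ge s^{-3},\qquad s^{-1/5}\le D_i/L\le s .
\]
\end{definition}

The purpose of this section is to prove the following result.

\begin{proposition}\label{prop:flow}
Let $t\ge t_*$. Assume that $\lambda\in[1/2,2]$ on $[0,t]$ and that all times in $[t_*/2,t]$ are regular. Then, at time $t$, we have $k,\tilde k\le g(\log t)^C$ and
\[
(\log V)'=-(1+o(1))\lambda g,\qquad(\log D_i)'=\frac{\sigma w}{D_i}-\Big(\frac{\kappa_i}4+o(1)\Big)\lambda g,
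\]
where $o(1)\to0$ as $t\to\infty$, uniformly in $L$ and $\beta$.
\end{proposition}

\subsection{Moments and early times}

Let $\mu=\tau/\chi$. As long as $\lambda\in[1/2,2]$, we have $e^s/4\le\chi_s\le4e^s$.

\begin{lemma}\label{lem:moments}
On some time interval, suppose that $k\le1/10$ and that a function $R$ satisfies $(\log R^2)'\ge3\lambda/4$ and $\xi_i^2+\sigma\le CR^2$. Then each ratio $R^{-n}\sum_x|x|_i^n\mu(x)$ is bounded on this interval in terms of $C$, $n$ and the initial values of these ratios.
\end{lemma}

\begin{proof}
We have $\mu'\le\lambda(\mu\jh\mu-(1-k)\mu)$. Consider a subadditive length on $\Gamma_i$ whose moments $m_n$ under $\mu$ satisfy $m_2\le CR^2$. By induction on $n\ge3$, the triangle inequality gives $m_n'\le\lambda(1.1\,m_n+C_nR^n)$. Since $(R^n)'\ge\frac98\lambda R^n$, the ratio $m_n/R^n$ stays bounded. This applies to the length in the abelianisation, and so settles the case of $\Z^n$.

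In a Heisenberg factor, let $z$ be the central exponential coordinate. It is centred under symmetric laws, and additive up to a bilinear form on the abelianisation. Thus $Z=\sum z^2\mu$ satisfies $Z'\le\lambda(1.2\,Z+CR^4)$, and $Z/R^4$ stays bounded. The word length then satisfies $m_2\le CR^2$, and the first paragraph applies to it.
\end{proof}

\begin{lemma}\label{lem:early}
Let $t\le t_*$ and assume that $\lambda\in[1/2,2]$ on $[0,t]$. Then $k,\tilde k\le CL^{-2}$ and $V\ge1/2$ at time $t$. If $t\ge t_*/2$, then moreover $D_i\asymp L$ and $g\asymp L^{-3}$, the time $t$ is regular with strict inequalities, and $\sum_x|x|_i^n\mu(x)\le C_n\xi_i^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:cut}, we have $\|W_1\|_1\le2\chi^5$ and $\|W_2\|_1\le6\chi^7$. Hence $k$ and $V\tilde k$ are at most $C\chi^3\sigma^{-3}\le CL^{-2}$. Thus $V'\ge-CL^{-2}$ and $V\ge1/2$. Next, $D_i'\le\sigma w+4kD_i$ gives $D_i\le CL$, so Lemma~\ref{lem:moments} applies with $R^2=L\chi$. By Cauchy--Schwarz, $\sum h_i^2E\le C\sqrt k\,L\chi^2$, so that $|D_i'-\sigma w|\le C$. As $\sigma w=\beta L(1+t)^{-\vartheta}$, we get $D_i\asymp L$ for $t\ge1$, and the other claims follow.
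\end{proof}

For the rest of the section, we work under the hypotheses of Proposition~\ref{prop:flow}. Put
\[
\eps=t^{-1/5},\qquad c_0=3\vartheta+4,\qquad t_l=t-(4-l)(c_0+1)\log t\quad(l=1,2,3),\qquad t_0=t_1-\mathsf Q\log t,
\]
where $\mathsf Q$ is a large constant. We abbreviate $\chi_{t_0}$ to $\chi_0$, and similarly for other quantities. The symbol $\lesssim$ allows constants and powers of $\log t$. Exponents of $t$ denoted by $C$ do not depend on $\mathsf Q$, so that a relative error $t^{C-\mathsf Q/2}$ is \emph{negligible}.

All times considered below are within $O(\log t)$ of $t$. Over this window, $V$, $D_i$ and $g$ vary by a factor $1+O(\eps)$, and we use these letters, as well as $\LL$, for their values at time $t$. Regularity and Lemmas~\ref{lem:moments} and~\ref{lem:early} give
\begin{equation}\label{eq:window}
\begin{gathered}
ct^{9/5}\le\xi_i^2/\sigma\le Ct^{\vartheta+1},\qquad\|\jh\|_\infty\le t^{c_0}\xi^{-6},\qquad\sum_x|x|_i^n\mu(x)\le C_n\xi_i^n,\\
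\|T(r,s)\|_1=(1+O(\eps))\chi_s/\chi_r,\qquad g\ge t^{-C},\qquad g/V=(c_\Gamma g/D^3)^{1/2}\le C\eps .
\end{gathered}
\end{equation}
The last inequality will allow us to lose one factor of $V$ in second-order terms.

\subsection{The two-point function}

Let $m_s=1/\chi_t+\int_s^tw$ and $G_s=(m_s+\LL)^{-1}$. By \eqref{eq:exact}, we have $m_s\chi_s=1+O(\eps)$.

\begin{lemma}\label{lem:op}
For $s\in[t_0,t]$, we have $\|\tau_s\jh_s-G_s\|_\op\le C\eps/m_s$.
\end{lemma}

\begin{proof}
Let $b=s-(\vartheta+3)\log t$ and $\tilde\lambda=\lambda(1-k)$. We have
\[
\mu'=\tilde\lambda(\mu\jh\mu-\mu)+e,\qquad e=\lambda k\,\mu\jh\mu-E/\chi .
\]
Let $\nu$ solve the same equation without $e$, starting from $\nu_b=(1+\sum_i\xi_i(b)^2\Delta_i)^{-1}$. It is a function of the commuting operators $\Delta_i$, and $((\nu^{-1}-1)/\chi)'=w(1-k)(1-\jh)$ lies between $0$ and $\sigma w\Delta$. Therefore
\begin{equation}\label{eq:nu}
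\nu_r^{-1}=1+(1+O(\eps))\chi_r\LL\qquad(b\le r\le s).
\end{equation}
The difference $\delta=\mu-\nu$ satisfies $\delta'=\tilde\lambda((\mu\jh-1)\delta+\delta\jh\nu)+e$. The evolution acting on the left is a contraction. The one acting on the right, from time $r$ to time $s$, is
\[
\Phi_r=\exp\int_r^s\tilde\lambda\,\jh\nu=\frac{\chi_s\nu_s}{\chi_r\nu_r}\le C\Big(1+\frac1{\chi_r\LL}\Big).
\]
Duhamel's formula gives $\|\delta_s\jh_s\|_\op\le\|\delta_b\Phi_b\jh_s\|_\op+\int_b^s\|e_r\Phi_r\|_\op\,dr$.

We apply Lemma~\ref{lem:taylor} with $R_i=\xi_i$. The kernel $e_r$ is symmetric with zero sum, and $\sum\langle x\rangle^2|e_r|\le C\sqrt k$ by Cauchy--Schwarz. Using the lemma where $\chi_r\LL\le1$, and $\|e_r\|_1\le4k$ elsewhere, we get $\|e_r\Phi_r\|_\op\le Ct^{-1/4}$. By the choice of $\nu_b$, the lemma applies to $\delta_b$ with $n=3$, so that
\[
\|\delta_b\Phi_b\jh_s\|_\op\le C\big\|\big((\chi_b\LL)^{3/2}+(\chi_b\LL)^{1/2}\big)\jh_s\big\|_\op\le C\max_i\xi_i(b)/\sqrt{\sigma(s)}\le C/t .
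\]
It remains to use \eqref{eq:nu} and the bound $\|\nu_s(1-\jh_s)\|_\op\le C\max_i\sigma/\xi_i^2$.
\end{proof}

\begin{lemma}\label{lem:smooth}
For $t_0\le r\le s\le t$, we can write $T(r,s)=T^\flat+\int_r^sT^u\,du$ with non-negative kernels satisfying
\[
\|T^\flat\|_1\lesssim1,\qquad\|T^u\|_1\lesssim\chi_u/\chi_r,\qquad\|T^u\|_\infty\lesssim(\chi_u/\chi_r)\,\xi_u^{-6}.
\]
\end{lemma}

\begin{proof}
Consider a product of $n_0$ probability kernels $f_v=\mu_v\jh_v$ with times $v\ge u$. In all factors but the last, write $f_v$ as $m_vG_v$ plus an operator of norm $O(\eps)$, and expand. By \eqref{eq:heat}, we have $\Tr(m_vG_v)^4\le C\xi_u^{-6}$. By H\"older's inequality, a term with at least two factors $m_vG_v$ thus has $\ell^2$ norm $O(\xi_u^{-3})$. Any other term has $\ell^2$ norm at most $(C\eps)^{n_0-2}t^{c_0/2}\xi_u^{-3}$, thanks to the kernel $\jh$ in the last factor. For a large constant $n_0$, the product therefore has $\ell^2$ norm $O(\xi_u^{-3})$. A product of $2n_0$ such kernels is then bounded by $C\xi_u^{-6}$.

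Now expand $T(r,s)$ as a series of time-ordered integrals of products of the $\lambda_vf_v$. Let $T^\flat$ collect the terms with fewer than $2n_0$ factors, and $T^u$ those in which the $2n_0$-th latest time is $u$.
\end{proof}

\subsection{Diagrams}

Fix $r\in[t_1,t]$. A \emph{line of weight $\omega$} is a sum $f^\sharp+f^\flat$ of non-negative kernels with
\[
\|f^\sharp\|_1\lesssim\omega,\qquad\|f^\sharp\|_{3/2}\lesssim\omega\,\xi_r^{-2},\qquad\|f^\flat\|_1\lesssim\omega\,t^{1-\mathsf Q}.
\]
The product $\chi_u\xi_u^{-2}$ is nearly constant. By Lemma~\ref{lem:smooth}, the kernels $T(t_0,r)$, $I_r$ and $\tau_r$ are therefore lines, of weights $\chi_r/\chi_0$, $\chi_r/\chi_0^2$ and $\chi_r$.

For a kernel $Y\ge0$, define
\[
\|Y\|_{(r)}=\xi_r^{-6}\|Y\|_1+\sup\big\{\Tr(XY):\ X\ge0,\ \|X\|_1\le1,\ \|X\|_\infty\le t^{c_0}\xi_r^{-6}\big\}.
\]
Multiplying $Y$ on either side by a kernel $f\ge0$ increases this norm by a factor at most $\|f\|_1$. Moreover,
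\begin{equation}\label{eq:transport}
\|T(s,r)YT(s,r)^*\|_{(r)}\lesssim\|Y\|_{(s)}\qquad(t_1\le s\le r).
\end{equation}
For the first part of the norm, this holds because $\chi_u^2\xi_u^{-6}\le C\chi_s^2\xi_s^{-6}$ when $u\ge s$. For the second, decompose $T^*XT$ by Lemma~\ref{lem:smooth}. The term with two factors $T^\flat$ is an admissible $X$ at time $s$, up to logarithms. The other terms are $\lesssim\xi_s^{-6}$ pointwise, by the same inequality.

A \emph{diagram} is a tree whose edges carry lines and whose inner vertices carry non-negative left-invariant functions. The \emph{mass} of a vertex is the sum of its function with one variable fixed. Two leaves are called $x$ and $y$. There may be two further leaves $u$ and $v$, in which case we include a factor $\jh_r(u,v)$ and put $\ell=2$. Otherwise we put $\ell=1$. Summing over all variables except $x$ and $y$ produces a kernel $Y$. Let $\Omega$ be the product of the weights of the lines and the masses of the vertices.

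\begin{lemma}\label{lem:diagram}
We always have $\|Y\|_{(r)}\lesssim t^{2c_0}\Omega\,\xi_r^{-6\ell}$. Assume that the path from $x$ to $y$ has at least three edges. If $\ell=2$, assume the same of the path from $u$ to $v$, and that the union of the two paths has at least six edges. Then $\|Y\|_{(r)}\lesssim\Omega\,\xi_r^{-6\ell}$.
\end{lemma}

\begin{proof}
For the first bound, replace $X$ and $\jh_r$ by their suprema and sum over the tree. The same computation shows that the terms containing some $f^\flat$ are negligible, so we replace every line by $f^\sharp$.

Regard $X$ and $\jh_r$ as extra edges, which creates a graph with $\ell$ independent cycles. We claim that one can remove $\ell$ lines at random so that a spanning tree remains and each line is removed with probability at most $1/3$. This is clear if $\ell=1$. If $\ell=2$, let $n_1,n_2,n_3$ count the lines on the first path only, on the second only, and on both. Removing two lines from different classes leaves a spanning tree. Any two of the $n_l$ add up to at least $3$, and all three add up to at least $6$. Hence there are $\alpha_l\in[0,\min(1,n_l/3)]$ with sum $2$. Spare the class $l$ with probability $1-\alpha_l$, and remove a uniform line from each of the other two. This proves the claim.

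At each vertex, freeze the relative positions of the variables. We are left with one group element per vertex, and each edge $e$ carries a two-sided translate $f_e$ of its kernel. Let $1/p_e\ge2/3$ be the probability that $e$ is kept, and let $\varpi$ be the law of the spanning tree. Then
\[
\prod_ef_e=\prod_{\mathcal T}\Big(\prod_{e\in\mathcal T}f_e^{p_e}\Big)^{\varpi(\mathcal T)},
\]
so H\"older's inequality bounds the sum by $\prod_e\|f_e\|_{p_e}$. The extra edges have $p_e=1$. By interpolation, a line of weight $\omega$ contributes $\lesssim\omega\,\xi_r^{-6(1-1/p_e)}$. Since $\sum_e(1-1/p_e)=\ell$, this gives the desired bound on $\Tr(XY)$. Without the edge $X$ there is one cycle less, and the same argument bounds $\xi_r^{-6}\|Y\|_1$.
\end{proof}

Let us compute $\Omega$ for a tree of Section~\ref{sec:trees} with $n$ leaves. If the tree is cubic, then $\Omega\asymp V^{n-2}\chi_r^{2n-3}$. By the tree-graph inequalities, a vertex of degree $l$ of either kind has mass $O(\chi_0^{2l-3})$. Any tree that is not cubic therefore has $\Omega\le Ct^{-\mathsf Q}\chi_r^{2n-3}$, and is negligible by the first bound of Lemma~\ref{lem:diagram}. From now on, we only discuss cubic trees. In $F_1$ and $F_2$, the path from $x$ to $y$ contains the separating edge, so that
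\begin{equation}\label{eq:oneloop}
\|F_1\|_{(r)}\lesssim g\chi_r^2,\qquad\|F_2\|_{(r)}\lesssim gM_r\chi_r .
\end{equation}
Taking $r=t$ and $X=\jh_t$ already gives $k,\tilde k\lesssim g$.

\subsection{The tree bound is sharp}

\begin{lemma}\label{lem:sharp}
At time $t$, we have $\|F_1-W_1\|_{(t)}\lesssim\sqrt\eps\,g\chi^2$ and $\|F_2-W_2\|_{(t)}\lesssim\sqrt\eps\,gM\chi$.
\end{lemma}

\begin{proof}
We first treat a single cluster. For $n=1,2$, let $\rho_n(x,u)=\sum_{a_1,\dots,a_n}\tau(xua_1\dots a_n)$. Define $\bar\rho_n$ from $\bar\tau$ in the same way, and put $z_n=\bar\rho_n-\rho_n\ge0$ and $\Omega_n=V^n\chi^{2n+1}$. As $\|\bar\rho_1\|_1=M_0\|T\|_1^3$, we have $\|z_1\|_1\le C\eps\Omega_1$. On $[t_1,t]$, Russo's formula gives
\[
N'=4\lambda N+3wM^2-(\text{interaction terms}),
\]
and the interaction terms are $\lesssim g\Omega_2$ by Lemmas~\ref{lem:trees} and~\ref{lem:diagram}. Comparing with the equation for $\bar\tau$, we get $\|z_2\|_1'\le4\lambda\|z_2\|_1+C\eps\Omega_2$. Since $\Omega_2$ grows like $\chi^5$, it follows that $\|z_2\|_1\lesssim\eps\Omega_2$ on $[t_2,t]$.

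In $\bar\rho_n$, the path from $x$ to $u$ contains at least two lines. By Young's inequality, $\bar\rho_n$ has $\ell^3$ norm $\lesssim\Omega_n\xi^{-4}$, apart from a kernel of negligible mass. Interpolating between $\ell^1$ and $\ell^3$, we see that on $[t_2,t]$ and up to negligible terms, $z_n$ is a line of weight $\sqrt\eps\,\Omega_n$.

Now let $Y_n=F_n-W_n\ge0$. Take $B=yb$, and $A=xa$ or $A=xa\tilde a$. Subtracting \eqref{eq:W} from \eqref{eq:F} and summing over $a$, $\tilde a$ and $b$ gives
\begin{align*}
Y_1'&=2\lambda Y_1+\tau jY_1+Y_1j\tau+\mathcal E_1,\\
Y_2'&=3\lambda Y_2+\tau jY_2+Y_2j\tau+(wM+2\rho_1j)Y_1+\mathcal E_2 .
\end{align*}
We claim that for $r\in[t_2,t]$, the positive part of $\mathcal E_n$ has norm $\lesssim\sqrt\eps\,g\chi^2(V\chi^2)^{n-1}$. The kernel $\mathcal E_n$ consists of four types of terms.

\smallskip
\emph{(i) The term $j(u,v)[\bar\tau(Au)\bar\tau(vB)-\tau(Au)\tau(vB)]$.} It contributes at most $z_nj\bar\rho_1+\bar\rho_njz_1$. We view $j$ as a vertex of degree two. There are at least three lines between $x$ and $y$, one of which brings a factor $\sqrt\eps$, and Lemma~\ref{lem:diagram} applies.

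\smallskip
\emph{(ii) The terms $j(u,v)F(A_1u;B)(\bar\tau-\tau)(vA_2)$.} They vanish for $n=1$. For $n=2$, they add up to $(w\|z_1\|_1+2z_1j)F_1$, and we use \eqref{eq:oneloop}.

\smallskip
\emph{(iii) The term $j(u,v)W(Au;vB)$.} We bound $W$ by $F$. The paths from $x$ to $y$ and from $u$ to $v$ both contain the separating edge. On its $A$ side, there are at least three leaves, so some further internal edge has $x$ or $u$ behind it. With the four edges at $x,y,u,v$, the union of the paths has at least six edges. Lemma~\ref{lem:diagram} gives the claim with $g$ in place of $\sqrt\eps$.

\smallskip
\emph{(iv) The terms $j(u,v)\Theta(A_1u,vA_2,B)$ and $j(u,v)\Theta(B_1u,vB_2,A)$.} In each of them, one of the three families has two points and the others have at most three. We apply Lemma~\ref{lem:three} and then Lemma~\ref{lem:trees}. This produces diagrams in which $z$ is a cubic vertex of mass $1$. Each has two internal edges that separate two different families from the rest: the separating edge of $F$, and one of the edges at $z$.

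The leaves $x$ and $y$ belong to different families, and so do $u$ and $v$. Hence each of the two paths contains one of these two edges. Every family contains exactly one of $x,y$ or exactly one of $u,v$. Hence both edges lie in the union of the paths, and Lemma~\ref{lem:diagram} applies. Compared with (iii), a factor $V$ is missing at $z$. We thus obtain the claim with $g/V\le C\eps$ in place of $\sqrt\eps$.

\smallskip
We solve the equation for $Y_1$ from time $t_2$ by Duhamel's formula. The term $2\lambda Y_1$ is absorbed by dividing by $\chi^2$. By \eqref{eq:transport}, the contribution of $\mathcal E_1$ to $\|Y_1\|_{(r)}/\chi_r^2$ is $\lesssim\sqrt\eps\,g$. The contribution of the initial value is
\[
\lesssim t^{c_0}\xi_r^{-6}\Big(\frac{\chi_r}{\chi_{t_2}}\Big)^2\frac{\|F_1(t_2)\|_1}{\chi_{t_2}^2}\lesssim t^{c_0}g\,\frac{\chi_{t_2}}{\chi_r},
\]
which is $\lesssim g/t$ for $r\ge t_3$. This proves the bound on $Y_1$ throughout $[t_3,t]$. On that interval, the term $(wM+2\rho_1j)Y_1$ obeys the same bound as $\mathcal E_2$. The same argument, started at $t_3$, then gives the bound on $Y_2$.
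\end{proof}

\subsection{Proof of Proposition~\ref{prop:flow}}

It remains to evaluate the trees at time $t$. Write $m=m_t=1/\chi$, $G=G_t$ and $T=T(t_0,t)$. Fix $i$, and let $|q|\le1/\xi_i$. We show that
\begin{align}
\sum_x\bar E_q(x)&=wV^2\,\hat G(q)^2\Tr\big[(\jh G^2)_q\,G\big]+\mathrm{error},\label{eq:eval1}\\
\frac{\Tr(\jh F_2)}{M\chi}&=V^2\Tr(\jh G^3)+2mV^2\Tr(\jh G^4)+\mathrm{error},\label{eq:eval2}
\end{align}
with errors $\lesssim\eps g\chi$ and $\lesssim\eps g$ respectively.

There is a single cubic tree in $F(xa;yb)$. Its contribution to the left-hand side of \eqref{eq:eval1} is
\[
M_0^2\,|\hat T(q)|^2\Tr\big[(T^*jT)_q\,U\,I_t\,U^*\big],\qquad U(y,z)=\frac1{M_0}\sum_b\tau_{t_0}(yzb)\,e^{\mathrm iq(h_i(b)-h_i(y))}.
\]
Note that $\|U\|_\op\le1$. In applications of \eqref{eq:FK}, we majorise $\jh_t$ by $\varphi=\exp(-\sigma\LL/\max_lD_l)$. By \eqref{eq:heat} and \eqref{eq:window}, we have $\Tr(\varphi G^3)\lesssim D^{-3}$ and $\Tr\varphi\le t^{c_0}\xi^{-6}$. We make three replacements.

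First, we expand every $T$, including those inside $I_t$, in powers of $\tau_sj_s$, and replace each $\tau_sj_s$ by $w_sG_s$. This turns $T(t_0,s)$ into $T_s^\circ=(m_0+\LL)G_s$, and $I_t$ into $I^\circ=\int_{t_0}^t(T^\circ_s)^2j_s\,ds$. By Lemma~\ref{lem:op} and \eqref{eq:FK}, each error term is bounded by the trace obtained on replacing the differences $\tau_sj_s-w_sG_s$ by the scalar $C\eps$, the operator $U$ and the earlier kernels $\jh_s$ by $1$, $\jh_t$ by $\varphi$, and $q$ by $0$. Summing the series, the error in the trace is $\lesssim(e^{C\eps\log t}-1)\,wm_0^4D^{-3}$. In the same way, $\hat T(q)=(1+O(\eps\log t))\,m_0\hat G(q)$.

Second, we replace $U$ by $1$. The tree-graph inequality and \eqref{eq:window} bound the first moments of the normalised three-point function at time $t_0$ by $C\max_l\xi_l(t_0)/V$. Hence
\[
\|(\jh^{1/2})_q(U-1)\|_\op\le C\big(\sigma^{-1/2}+|q|\big)\max_l\xi_l(t_0)/V\le t^{C-\mathsf Q/2}.
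\]
Since $\jh$ commutes with $T^\circ_t$, the error is negligible.

Third, we use $\int_{t_0}^tw_sG_s^2\,ds=G-G_{t_0}$ and $1-\jh_s\le\sigma(s)\Delta$. They give
\[
|T^\circ_t/m_0-G|\lesssim\chi_0,\qquad|I^\circ/m_0^2-G|\lesssim\eps G+\chi_0 .
\]
By \eqref{eq:FK}, we may replace $T_t^\circ$ by $m_0G$ and $I^\circ$ by $m_0^2G$. As $M_0m_0^3=(1+O(\eps))V$, we obtain \eqref{eq:eval1}.

There are three cubic trees in $F(xa\tilde a;yb)$. In one of them, $a$ and $\tilde a$ are attached to the same vertex. Summing them out leaves the previous trace with $q=0$, and gives the first term of \eqref{eq:eval2}. The other two have an additional vertex and an additional edge on the path from $x$ to $y$. We make the same replacements. Once the two vertices adjacent to $T^*jT$ have been replaced by $1$, the kernel $\jh$ can be commuted next to the third one. Each of these trees gives $mV^2\Tr(\jh G^4)$, which proves \eqref{eq:eval2}.

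By Lemma~\ref{lem:sharp}, both formulas remain true for $E$ and $W_2$, with $\sqrt\eps$ in place of $\eps$. Taking $q=0$ and using Lemma~\ref{lem:traces}, we find
\[
\tilde k-k=2mV^2\Tr(\jh G^4)+o(g)=g/3+o(g).
\]
Together with \eqref{eq:exact}, this gives the equation for $V$.

For $D_i$, we compare second derivatives in \eqref{eq:eval1}. The main term is the Fourier transform of a symmetric positive measure on $\Z$. By the heat kernel bounds, its fourth moment is $\lesssim g\chi\xi_i^4$. Splitting the sum at $|h_i|=t^{1/200}\xi_i$ and using high moments in \eqref{eq:window}, we also get $\sum h_i^4E\lesssim t^{1/50}g\chi\xi_i^4$. Now $h^2=2q^{-2}(1-\cos qh)+O(q^2h^4)$. The choice $q=t^{-1/40}/\xi_i$ shows that the two second moments differ by $o(g\chi\xi_i^2)$. Since $\sum h_i^2G=2D_i\chi^2$, this reads
\[
\frac1{2\chi^2}\sum_xh_i(x)^2E(x)=2\lambda D_iV^2\Tr(\jh G^3)+\frac{wV^2}2\sum_zh_i(z)^2(\jh G^2)(z)G(z)+o(gD_i).
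\]
The first term is $2\lambda kD_i+o(gD_i)$, and cancels in \eqref{eq:exact}. By Lemma~\ref{lem:traces}, the second is $(\kappa_i/4+o(1))\lambda gD_i$. This completes the proof.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:two}}\label{sec:proof}

We first find a value of $\beta$ for which the flow can be followed forever.

\begin{proposition}\label{prop:forever}
If $L$ is large, there is $\beta\in(1/2,2)$ for which the hypotheses of Proposition~\ref{prop:flow} hold for all $t\ge t_*$. For this $\beta$, as $t\to\infty$,
\[
\lambda_t\to1,\qquad V_t=t^{-4/(8-\kappa)+o(1)},\qquad D_i(t)=t^{-\kappa_i/(8-\kappa)+o(1)}.
\]
\end{proposition}

\begin{proof}
Fix $\beta\in[1/2,2]$. We claim that times after $t_*/2$ are regular for as long as $\lambda$ stays in $[1/2,2]$. Up to $t_*$, this is Lemma~\ref{lem:early}. Suppose that it holds up to some $t\ge t_*$. On $[t_*,t]$, we have $\sigma w/D_i\le2s^{-9/5}$, and Proposition~\ref{prop:flow} gives
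\begin{equation}\label{eq:g}
(1/g)'=\Big(2-\frac\kappa4+o(1)\Big)\lambda+\frac1g\sum_i\frac{d_i\,\sigma w}{2D_i}.
\end{equation}
By Lemma~\ref{lem:traces}, we have $\kappa_i\le1/3$ and $\kappa\le1$. Also, $\int_{t_*}^t\lambda\ge\log(\chi_t/\chi_{t_*})\ge t-t_*-2$. Hence
\[
1/g_t\ge cL^3+1.7\,(t-t_*-2)>t.
\]
As $\lambda g\le2/s$, the proposition also gives $V_t\ge\frac12(t_*/t)^{2.1}$ and $cL(t_*/t)^{2/11}\le D_i(t)\le CL$. It bounds $k$, $\tilde k$ and $|(\log D_i)'|$ by $(\log t)^C/t$. All the inequalities defining regularity are thus strict at time $t$, and the claim follows by continuity.

In particular, $k\le1/10$ until $\lambda$ leaves $[1/2,2]$. We have $\lambda_0=\beta$ and $\lambda'=\lambda(\lambda(1-k)-1)$, which is positive when $\lambda=2$ and negative when $\lambda=1/2$. The susceptibility is continuous in $(\beta,t)$ where it is finite. The sets of $\beta$ for which $\lambda$ first exits through $2$, respectively through $1/2$, are therefore disjoint, non-empty and relatively open in $[1/2,2]$. By connectedness, there is some $\beta$ for which $\lambda$ never exits.

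For this $\beta$, we have $\chi_t\to\infty$ and $k\to0$. Thus $1/\chi_t=\int_t^\infty w(1-k)\sim w_t$, that is, $\lambda_t\to1$. In \eqref{eq:g}, the coefficient of $1/g$ is $O(t^{-9/5})$. Gr\"onwall's lemma gives $1/g=O(t)$, and then $1/g\sim(2-\kappa/4)t$. It remains to integrate the equations of Proposition~\ref{prop:flow}.
\end{proof}

We fix this value of $\beta$. We shall see that it is $\beta_c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_t=M_t/\chi_t=V_t\chi_t^2$. By Lemma~\ref{lem:trees}, we have $N_t\le CV_t^2\chi_t^5$. Under the size-biased law at time $t$, the variable $|K|/n_t$ thus has mean $1$ and bounded second moment. With probability bounded below, it lies in some fixed interval $[1/2,C]$. Hence
\begin{equation}\label{eq:lower}
\PP_\beta(|K|\ge n_t/2)\ge c\chi_t/n_t .
\end{equation}
For the same reason, the function $\psi_s=\EE_s[1-e^{-|K|/n_t}]$ satisfies $\psi_t\le(1-c)\chi_t/n_t$. By Russo's formula and conditioning on $K$,
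\[
\psi_s'\le w_s\,\EE_s\big[|K|e^{-|K|/n_t}\big]\,\psi_s\le w_sn_t\psi_s^2 .
\]
Since $\int_t^\infty w=\lambda_t/\chi_t$ and $\lambda_t\to1$, we get $1/\psi_\infty\ge1/\psi_t-\lambda_tn_t/\chi_t\ge c'n_t/\chi_t$ for large $t$. Therefore
\begin{equation}\label{eq:upper}
\PP_\beta(|K|\ge n_t)\le C\chi_t/n_t .
\end{equation}

By \eqref{eq:upper}, there is no infinite cluster under $\PP_\beta$, so $\beta\le\beta_c$. As $\chi_t\to\infty$, sharpness of the phase transition \cite{DT16} gives $\beta\ge\beta_c$.

Finally, $\chi_t/n_t=(V_tn_t)^{-1/2}$, and $n_t$ is continuous with $\log n_t\sim2t$. By \eqref{eq:lower}, \eqref{eq:upper} and Proposition~\ref{prop:forever}, the theorem holds with
\[
\hat\delta=\frac2{8-\kappa}.
\]
By Lemma~\ref{lem:traces}, $\kappa$ equals $1$ for $\Z^6$, $9/\pi^2$ for $H_5$, and $1/3+8\log2/\pi^2$ for $H_3\times\Z^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
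Here $\Gamma$ has a single factor. Choose $t$ such that $r=C\xi_t$, with $C$ a large constant. By \eqref{eq:window}, we have $\sum_{|x|\le r}\tau_t(x)\ge\chi_t/2$. For $s\ge t$, the kernel $\tau_s$ is a line of weight $\chi_s$ at time $s$. By Young's inequality, $\tau_s^\sharp j_s\tau_s^\sharp$ has $\ell^3$ norm at most $(\log s)^C\chi_s\xi_s^{-4}$. The rest of $\tau_sj_s\tau_s$ is bounded by $\chi_s\xi_s^{-6}$. Hence
\[
\sum_{|x|\le r}\PP_{\beta_c}(o\longleftrightarrow x)\le\chi_t+\int_t^\infty(\log s)^C\chi_s\,(r/\xi_s)^4\,ds\le(\log t)^{C'}\chi_t .
\]
We conclude by noting that $\chi_t\asymp r^2/D_t$, that $t\sim2\log r$, and that $\hat\eta=\kappa_1/(8-\kappa)$.
\end{proof}

\section{Bounded degree and lower dimensions}\label{sec:questions}

The tail of $J$ allowed us to approach criticality by adding edges that are shorter than the correlation length only by a power of its logarithm. It has no effect on the exponents, because its contribution $\sigma w/D_i$ to the flow is integrable. We therefore expect a positive answer to the following question.

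\begin{question}
Does Theorem~\ref{thm:main} hold, with the same exponents, for Bernoulli percolation on the standard Cayley graphs of $H_5$ and $H_3\times\Z^2$?
\end{question}

The three values of $\hat\delta$ differ by less than two percent. Heuristically, the first-order coefficients that produce logarithmic corrections in dimension six also drive the departure from mean-field exponents in lower dimensions. A discrepancy of a similar relative size in that departure would be hard to detect in the simulations of \cite{HH22}.

\begin{question}
Do $\Z^4$ and $H_3$ have different critical exponents?
\end{question}

\end{document}
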